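# Finite-time singularities of smooth density patches in two-dimensional viscous flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth interfaces between viscous incompressible fluids in the plane can become singular in finite time. Two drops of arbitrary shape start from rest and are driven by a $C_c^\infty$ force. They form corners and collide, and the velocity gradient blows up. The densities are arbitrary positive constants, and the viscosity contrast can be arbitrarily small. A single density patch can break down in the same way for every non-constant smooth viscosity law $\mu(\rho)$.

## 1. Introduction

We consider the inhomogeneous Navier–Stokes equations on $\mathbb R^2$:

$$
\begin{gathered}
\rho(\partial_tu+u\cdot\nabla u)=\operatorname{div}\sigma+\rho f,\qquad \operatorname{div}u=0,\qquad \sigma=\mu(\nabla u+\nabla u^T)-pI,\\
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \partial_t\mu+u\cdot\nabla\mu=0 .
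\end{gathered}\tag{1}
$$

When $\rho$ and $\mu$ jump across curves, this is the free boundary problem for immiscible fluids without surface tension. The curves move with the fluid, and the velocity and traction are continuous across them. Lions [17] constructed global weak solutions and asked whether a density patch keeps the regularity of its boundary.

### Previous results

For constant viscosity the answer is yes, for data of any size. See Liao–Zhang [15], Gancedo–García-Juárez [8] and Danchin–Mucha [6].

For discontinuous viscosity, Maryani and Saito [18] developed the linear theory in general domains, and Saito–Shibata–Zhang [22] proved local well-posedness. The known global results, stated for $f=0$, need a smallness assumption:

- Small data: Denisova [7], Saito–Shibata–Zhang [22] and Liao–Zimmermann [16].
- A viscosity contrast below a threshold chosen after the data: Paicu–Zhang [21], Gancedo–García-Juárez [9] and Gancedo–García-Juárez–Luna-Velasco [10].

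The large-data problem is stated as open in [16].

Splash singularities are known for a single fluid bounded by vacuum [4, 5, 11]. Blow-up from rest under a $C_c^\infty$ force was recently obtained for the three-dimensional homogeneous equations by OpenAI; see Lei–Ren [14]. To our knowledge, no singularity was known for (1) in the plane with positive density and viscosity, smooth interfaces and a smooth force.

### New results

Call a solution *classical* if its interfaces are disjoint and $C^\infty$ in space-time, and $u,p$ are $C^\infty$ in each phase up to the interfaces. Call a weak solution *regular* on $[0,T']$ if $u\in H^1(\mathbb R^2\times(0,T'))$ and $\nabla u\in L^\infty$. Put

$$L(t)=e^{-1/(T-t)}.$$

**Theorem 1.** There is an open cone $\mathcal V\subset(0,\infty)^3$ which contains

$$(\mu_0,\mu_+,\mu_-)=(1,\ 1+c-\kappa c^2,\ 1-c-\kappa c^2)\tag{2}$$

for every $\kappa\in(0,1)$ and all sufficiently small $c>0$, and which has the following property.

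Let $(\mu_0,\mu_+,\mu_-)\in\mathcal V$, let $\rho_0,\rho_\pm>0$, and let $T>0$. Let $\Omega_\pm$ be any two bounded, simply connected $C^\infty$ domains with disjoint closures. Take initially $u=0$, with $(\rho,\mu)=(\rho_\pm,\mu_\pm)$ in $\Omega_\pm$ and $(\rho,\mu)=(\rho_0,\mu_0)$ elsewhere.

Then there is $f\in C_c^\infty(\mathbb R^2\times(0,\infty))$ for which (1) has a classical solution on $[0,T)$, with $u,p$ supported in a fixed compact set, such that as $t\to T$:

1. The distance between the drops is comparable to $L(t)$, and the maximal curvature of each interface is comparable to $1/L(t)$.
2. $\|\nabla u(t)\|_{L^\infty}\asymp L(t)^{-\varepsilon}$, where $\varepsilon>0$ depends only on the viscosities. The velocity stays bounded in $L^\infty\cap H^1$.
3. At time $T$ the drops meet at the origin, and each has an acute corner there. The force vanishes to infinite order at $(x,t)=(0,T)$.

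This is the only regular solution on $[0,T']$ for each $T'<T$. Hence no regular solution exists on $[0,T]$.

**Theorem 2.** Let $\tilde\mu:(0,\infty)\to(0,\infty)$ be smooth and non-constant, and let $\delta,T>0$. There are a bounded, simply connected $C^\infty$ domain $\Omega$, a positive initial density that is smooth on $\overline\Omega$ and constant outside, and a force $f\in C_c^\infty(\mathbb R^2\times(0,\infty))$ with the following properties. The viscosity $\mu=\tilde\mu(\rho)$ satisfies $\sup\mu/\inf\mu<1+\delta$. The solution starting from rest is classical on $[0,T)$. At time $T$ its interface touches itself, and the curvature and $\nabla u$ blow up at the rates in Theorem 1. No regular solution exists on $[0,T]$.

Thus, when smooth forces are allowed, the density patch problem has a negative answer for every non-constant smooth viscosity law. The singularity is caused by the viscosity contrast. Theorem 1 allows equal densities, and if the viscosities were also equal, the same force would produce a global smooth solution by the classical two-dimensional theory.

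We do not prove blow-up for $f=0$, for smooth densities, or for a viscosity taking only two values.

### Idea of the proof

We first find a steady Stokes flow in four sectors whose velocity is homogeneous of degree $1-\varepsilon<1$. The exponent $\varepsilon$ appears only at second order in the viscosity contrast. We then round the corners and obtain a scaling family of smooth steady flows, in which the gap between the drops has size $L$.

Fluid crosses this gap in time $L^\varepsilon$, which is far shorter than the collapse time scale $L/|L'|=(T-t)^2$. The time-dependent problem can therefore be solved to all orders by inverting steady operators. What remains is a smooth force.

Several tools are borrowed. Separation of variables in wedges is classical [19, 3]. Repeated elliptic correction of a rescaled steady state is familiar from type II blow-up [13]. Absorbing a flat residual into the force is also the last step of the three-dimensional construction [14].

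**Conventions.** Dividing the momentum equation by $\mu_0$, we assume (2). All smallness conditions on $c$ will be locally uniform in $\kappa$. So the admissible triples and their positive multiples form an open cone $\mathcal V$.

We write $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. Subscripts $0,\pm$ label the phases, and $[\,\cdot\,]$ denotes a jump. We set

$$\lambda=1-\varepsilon,\qquad k=2-\varepsilon .$$

We fix $\chi\in C_c^\infty((-1,1))$ with $\chi=1$ on $[-\frac12,\frac12]$.

## 2. A steady flow with unbounded strain

**Lemma 3.** For small $|c|$ there are numbers $\varepsilon$ and $m_\pm>1$, and piecewise smooth functions
$$\psi^h=|x|^kF(\theta),\qquad p^h=|x|^{-\varepsilon}P(\theta),$$
with the following properties. Let $\mu=\mu_\pm$ in the sectors $\pm x_1>m_\pm|x_2|$, and $\mu=1$ elsewhere. Then $\nabla p^h=\mu\Delta\nabla^\perp\psi^h$ in each sector. On the four rays, $\psi^h=0$ and the velocity and traction are continuous.

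All these objects depend smoothly on $(c,\kappa)$, and

$$\varepsilon=\frac2\pi\sqrt{\kappa(1-\kappa)}\;c^2+O(c^3).\tag{3}$$

For $c=0$ we have $m_+=m_-=m$, $p^h=0$ and $\psi^h=Q:=x_1^2-m^2x_2^2$.

*Proof.* Write $\mu\Delta\psi^h=|x|^{-\varepsilon}W(\theta)$. The Stokes equations become

$$F''+k^2F=W/\mu,\qquad W'=\varepsilon P,\qquad P'=-\varepsilon W.\tag{4}$$

On a ray where $F=0$, the shear stress is $-|x|^{-\varepsilon}W$ and the normal stress is $|x|^{-\varepsilon}(2\lambda\mu F'-P)$. The interface conditions are therefore

$$F=0,\qquad [F']=[W]=0,\qquad [P]=2\lambda[\mu]F'.\tag{5}$$

We solve on $[0,\pi]$ with $F'=P=0$ at both ends. The solution then extends to the circle with $F,W$ even and $P$ odd.

Take parameters $q>0$ and $e\in\mathbb R$. Put $\varepsilon=c^2e$ and $a_i=\arctan(\mu_iq)$. Solve (4) with $\mu=\mu_+$ from the initial values
$$W(0)=1,\qquad P(0)=F'(0)=0,\qquad F(0)=\frac{1-\sec a_+}{\mu_+k^2}.$$
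At the first zero $\theta_1$ of $F$, switch to $\mu_0$. At the second zero $\theta_2$, switch to $\mu_-$. Impose (5) at both. Let $\theta_3$ be the next zero of $F'$.

For $c=0$ we have $F=\frac14(1-\cos2\theta/\cos a_0)$, and $\theta_1=a_0/2$, $\theta_2=\pi-a_0/2$, $\theta_3=\pi$ are simple zeros. So the construction is smooth in $(c,\kappa,q,e)$ for small $c$. We must arrange that $\theta_3=\pi$ and $P(\pi)=0$.

Since $P=O(c)$, we have $W=1+O(c^3)$. Up to errors $O(c^3)$, we may therefore compute $F$ with $W\equiv1$. Its three pieces are then
$$
\frac1{\mu_+k^2}\Big(1-\frac{\cos k\theta}{\cos a_+}\Big),\quad
\frac1{k^2}\Big(1-\frac{\cos(k(\theta-\theta_1)+a_0)}{\cos a_0}\Big),\quad
\frac1{\mu_-k^2}\Big(1-\frac{\cos(k(\theta-\theta_2)-a_-)}{\cos a_-}\Big).
$$
Hence, up to $O(c^3)$,
$$F'(\theta_1)=q/k,\qquad F'(\theta_2)=-q/k,\qquad k\theta_3=2\pi+a_++a_--2a_0 .$$
Expanding $\arctan(\mu q)$ at $\mu=1$ gives
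$$\frac{k(\theta_3-\pi)}{c^2}=\pi e-\frac{2\kappa q}{1+q^2}-\frac{2q^3}{(1+q^2)^2}+O(c).$$
Integrating $P'=-\varepsilon W$ and adding the two jumps gives
$$\frac{P(\pi)}{c^2}=\frac1{c^2}\Big(-\pi\varepsilon+\frac{2\lambda q}{k}(2-\mu_+-\mu_-)\Big)+O(c)=-\pi e+2\kappa q+O(c).$$

Both quotients extend smoothly to $c=0$. There their sum is
$$\frac{2q^3}{1+q^2}\Big(\kappa-\frac1{1+q^2}\Big),$$
which has a simple zero at $q=\sqrt{(1-\kappa)/\kappa}$. The second quotient then has a simple zero at $e=2\kappa q/\pi$. The implicit function theorem gives the solution and (3).

Finally put $m_+=\cot\theta_1$ and $m_-=-\cot\theta_2$, and multiply the solution by a constant so that $\psi^h=Q$ for $c=0$. Here $m^2=(1+\sqrt\kappa)/(1-\sqrt\kappa)>1$. ∎

From now on $c>0$ is small, so that $0<\varepsilon<1/8$.

## 3. The equations on a reference domain

Choose a smooth function $\ell>0$ with $\ell(s)=|s|$ for large $|s|$, such that $\sqrt{m^{-2}+s^2}/\ell(s)$ is uniformly close to $1$. For $L>0$ the *reference interfaces* $\Sigma_\pm$ are the graphs
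$$x_1=h_\pm(x_2):=\pm m_\pm L\,\ell(x_2/L).$$
For $L=0$ we put $h_\pm=\pm m_\pm|x_2|$. Phase $0$ lies between the two graphs.

The actual interfaces are $x_1=H_\pm:=h_\pm+\eta_\pm(x_2,t)$. Define
$$\zeta=\sum_\pm\chi\Big(\frac{2(x_1-h_\pm)}{h_\pm}\Big)\eta_\pm,\qquad \Phi(x)=(x_1+\zeta,x_2),\qquad J=1+\partial_1\zeta .$$
When $J\asymp1$, the map $\Phi$ carries the reference phases diffeomorphically to the actual ones. Physical derivatives pull back to
$$D_1=J^{-1}\partial_1,\qquad D_2=\partial_2-(\partial_2\zeta)D_1,\qquad D_t=\partial_t-(\partial_t\zeta)D_1 .$$

The unknown is $w=(\psi,p,\eta)$, with $\psi,p$ given separately on each reference phase. Put $u=D^\perp\psi$, $\Delta_D=D_1^2+D_2^2$ and $N=(1,-\partial_2H)$, and form $\sigma$ with the derivatives $D$. Define
$$
\begin{aligned}
\mathcal N_L(w)&=\big(Dp-\mu\Delta_Du;\ \ [\psi];\ \ [D_1\psi];\ \ [\sigma]N;\ \ \psi_0|_{\Sigma}-L^k\big),\\
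\mathcal I(w)&=\Big(\rho(D_tu+u\cdot Du);\ \ 0;\ \ 0;\ \ 0;\ \ \int_0^{x_2}\partial_tH\,dx_2'\Big).
\end{aligned}
$$
The last four entries are taken on both interfaces.

The equation $\mathcal N_{L(t)}(w)+\mathcal I(w)=0$ implies (1) with $f=0$. Indeed, the $x_2$-derivative of its last entry is the kinematic condition $\partial_tH=u\cdot N$. Lemma 3 says that $w^h=(\psi^h,p^h,0)$ solves $\mathcal N_0(w^h)=0$.

Fix $\vartheta(x)=1-\chi(|x|/M)$. We take $M$ so large that, on the support of $\vartheta$, the phases and the cutoffs defining $\zeta$ are the same for $L=1$ as for $L=0$.

### Counting orders

We say that an unknown has *level $a$* if its components have orders $(a,\ a-2,\ a-\lambda)$. A residual has level $a$ if its components have orders $(a-3,\ a,\ a-1,\ a-2,\ a)$. For a scale of function spaces such as $S^b$, the boldface $\mathbf S^a$ denotes the corresponding product space, for unknowns and residuals alike.

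Give $\psi$ and $p$ the orders $k$ and $k-2$. Give $h,\eta,\zeta,L$ order $1$ and $J^{-1}$ order $0$. Let each spatial derivative lower the order by $1$. Inspection shows:

> **(H)** $\mathcal N_L(w)$ is a sum of products of such factors and has level $k$. Replacing one factor by the corresponding factor of an increment of level $a$ changes the level by $a-k$.

Let $R_a$ be the rescaling $G(y)\mapsto L^bG(x/L)$, applied to each component with its order $b$ at level $a$. Then $\mathcal N_L(R_kw)=R_k\mathcal N_1(w)$.

### Linearization and ellipticity

For an increment $v=(\hat\psi,\hat p,\hat\eta)$ we use Alinhac's good unknowns [2],
$$\dot\psi=\hat\psi-\hat\zeta D_1\psi,\qquad \dot p=\hat p-\hat\zeta D_1p .$$
Let $\dot u,\dot\sigma$ be their velocity and stress. The variation of $D_jg$ is $D_j\dot g+\hat\zeta D_1D_jg$. So the five entries of $\mathcal N_L'(w)v$ are

$$
\begin{gathered}
D\dot p-\mu\Delta_D\dot u+\hat\zeta D_1(Dp-\mu\Delta_Du);\qquad
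[\dot\psi]+\hat\eta[D_1\psi];\qquad [D_1\dot\psi]+\hat\eta[D_1^2\psi];\\
[\dot\sigma]N+\hat\eta[D_1\sigma]N-\partial_2\hat\eta\,[\sigma]e_2;\qquad
\dot\psi_0+\hat\eta D_1\psi_0 .
\end{gathered}\tag{6}
$$

Suppose that $\mathcal N_L(w)=0$ and that $D_1\psi_0\ne0$ on the interfaces. The last entry then expresses $\hat\eta$ through $\dot\psi_0$ and the data. Substituting it in the other entries gives the Stokes transmission problem for $(\dot\psi,\dot p)$, with extra interface terms of *lower order*.

The Stokes transmission problem is elliptic in the sense of Agmon–Douglis–Nirenberg [1], for $(\psi,p)$ as well as for $(u,p)$. To check the complementing condition, take a straight interface and a nonzero tangential frequency. There are two decaying modes on each side, and four conditions. If all jumps vanish, the energy identity gives $\nabla u+\nabla u^T=0$, so the solution is zero.

The Schauder theory of [1] therefore applies. Up to the interface, solutions have the Hölder regularity allowed by the data, the coefficients and the interface. Their local norms are bounded by those of the data and by the supremum of the solution on a larger set.

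We also record how to prescribe jumps. In physical coordinates let $d=x_1-H$. Adding $Ad^2$ to $\psi$ and $B$ to $p$ on one side changes the traction $\sigma N$ there by

$$2\mu|N|^2A\,N^\perp-B\,N.\tag{7}$$

So the traces of $\psi,\partial_1\psi,\partial_1^2\psi,p$ on one side can be chosen to produce any jumps $[\psi],[\partial_1\psi],[\sigma]N$.

## 4. Rounding the corners

In this section $L=1$. Let $S^b$ be the space of functions, smooth on each closed phase or on each interface, with $|\partial^\alpha g|\le C_\alpha\langle x\rangle^{b-|\alpha|}$ for all $\alpha$.

**Proposition 4.** For small $c>0$ there is a smooth $w_*$ such that
$$\mathcal N_1(w_*)=0,\qquad |J-1|\le\tfrac12,\qquad w_*-\vartheta w^h\in\mathbf S^{k-1/4}.$$
Moreover, $\mathcal N_1'(w_*)$ has a continuous linear right inverse $\mathcal G:\mathbf S^{3/2}\to\mathbf S^{3/2}$.

*Proof.* Constants in Steps 1–3 are independent of $c$.

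**Step 1: an approximate solution.** Let $\eta^\circ_\pm=\pm\big(\sqrt{1+m^2x_2^2}-m\ell\big)\in S^{-1}$, and let $\Phi^\circ$ be the associated map. By the choice of $\ell$, we may assume $|J-1|\le1/4$ for this map. Set
$$w^c=\big(Q\circ\Phi^\circ+\vartheta(\psi^h-Q),\ \ \vartheta p^h,\ \ \eta^\circ\big).$$
For $c=0$ this is an exact solution: the linear flow $\nabla^\perp Q$ with the hyperbola $Q=1$ as interface. Hence $\mathcal N_1(w^c)\to0$ with all derivatives on bounded sets as $c\to0$.

Near infinity, $w^c-w^h=(Q\circ\Phi^\circ-Q,\,0,\,\eta^\circ)$ is bounded in $\mathbf S^0$. By (H), so is $\mathcal N_1(w^c)$. Together these facts give

$$\mathcal N_1(w^c)\to0\quad\text{in }\mathbf S^{3/2}.\tag{8}$$

Lemma 3 gives two more facts about $w^c$. On the interfaces, $|D_1\psi_0|\ge C^{-1}\langle x\rangle^\lambda$. The jumps $[D_1\psi]$, $[D_1^2\psi]$, $[\sigma]$, $[D_1\sigma]$ are $O(c)$ in $S^{\lambda}$, $S^{\lambda-1}$, $S^{\lambda-1}$, $S^{\lambda-2}$ respectively.

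**Step 2: a uniform right inverse.** Fix $\gamma\in(0,1)$. Phase by phase, define the Hölder norm of order $b$ by
$$\|g\|_{C^{j,\gamma}(|x|\le2)}+\sup_{R\ge1}R^{-b}\|g(R\,\cdot)\|_{C^{j,\gamma}(1\le|x|\le3)} .$$
Let $X$ be the space of unknowns of level $3/2$ with $j=(3,1,3)$. Let $Y$ be the space of residuals of level $3/2$ with $j=(0,3,2,1,3)$.

By Step 1 and (6), $\mathcal N_1'(w^c):X\to Y$ differs by $o(1)$ in operator norm from
$$v\mapsto\big(D\dot p-\Delta_D\dot u;\ [\dot\psi];\ [D_1\dot\psi];\ [\dot\sigma]N;\ \dot\psi_0+\hat\eta D_1\psi_0\big),$$
in which all viscosities are replaced by $1$. We construct a bounded right inverse of this model operator, working in physical coordinates.

First remove the jump data, by extending suitable traces into the drops on dyadic pieces; see (7). It remains to solve
$$\nabla\dot p-\nabla^\perp\Delta\dot\psi=g$$
in the whole plane, where $g$ is piecewise Hölder and $O(\langle x\rangle^{-3/2})$. In complex notation, put
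$$\dot p-i\omega=\frac1{2\pi z}*(g_1+ig_2),$$
$$\dot\psi(x)=\frac1{2\pi}\int\Big(\log|x-y|-\mathbf 1_{|y|>1}\Big(\log|y|-\frac{x\cdot y}{|y|^2}\Big)\Big)\omega(y)\,dy .$$
These integrals converge and solve the equation, with $|\dot p|+|\omega|\le C\langle x\rangle^{-1/2}$ and $|\dot\psi|\le C\langle x\rangle^{3/2}$.

We have $\dot\psi\in W^{3,s}_{\rm loc}$ and $\dot p\in W^{1,s}_{\rm loc}$ for all $s<\infty$, so they have no jumps. Schauder estimates on rescaled dyadic annuli give the weighted Hölder bounds. The constants are uniform, because the rescaled interfaces are uniformly smooth and separated.

Finally, the last entry determines $\hat\eta$, with order $3/2-\lambda$. A Neumann series now gives a uniformly bounded right inverse $\mathcal G_c$ of $\mathcal N_1'(w^c)$.

**Step 3: the nonlinear problem.** Since $3/2<k$, (H) shows that $v\mapsto\mathcal N_1(w^c+v)$ is a uniformly $C^2$ map from a fixed ball of $X$ to $Y$. By (8), the map
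$$z\mapsto z-\mathcal N_1(w^c+\mathcal G_cz)$$
is a contraction on a ball of radius $o(1)$ in $Y$. Its fixed point gives a solution $w_*$ with $\|w_*-w^c\|_X=o(1)$.

The bound $|J-1|\le1/2$ and the lower bound for $|D_1\psi_0|$ hold for $w_*$. Also $\mathcal N_1'(w_*)\mathcal G_c=I+o(1)$, so $\mathcal N_1'(w_*)$ has a bounded right inverse $\mathcal G:Y\to X$.

**Step 4: smoothness.** Suppose the interfaces are $C^{j,\gamma}$ for some $j\ge3$. By Schauder theory, the physical velocity and pressure are piecewise $C^{j,\gamma}$ and $C^{j-1,\gamma}$. The stream function is then piecewise $C^{j+1,\gamma}$. The interfaces are level curves $\psi_0=1$ on which $\partial_1\psi_0\neq0$, so they too are $C^{j+1,\gamma}$.

This bootstrap is uniform on rescaled dyadic annuli and gives $w_*\in\mathbf S^k$. Interpolating on each annulus with the bound in $X$ gives $w_*-w^c\in\mathbf S^b$ for every $b>3/2$. We take $b=k-1/4$.

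Lastly, apply the Schauder estimates to (6) at $w_*$, after eliminating $\hat\eta$. They show that $\mathcal G$ is continuous on $\mathbf S^{3/2}$. ∎

We now fix $c$.

## 5. Collapse to infinite order

### Function classes

Let $L=L(t)$ and $r=(|x|^2+L^2)^{1/2}$. For functions of $(x_2,t)$ we use $(x_2^2+L^2)^{1/2}$ instead. The two weights are comparable on the interfaces and on the supports of the cutoffs defining $\zeta$. The key property of $L$ is

$$|L^{(j)}|\le C_{j,\nu}L^{1-\nu}\qquad\text{for all }j\ge0,\ \nu>0.\tag{9}$$

Let $A^b$ consist of the functions that are smooth on a closed reference phase, or on an interface, in some region $\{t<T,\ r<r_0\}$, and that satisfy
$$|\partial_t^j\partial_x^\alpha g|\le C_{j,\alpha,\nu}\,r^{\,b-|\alpha|-\nu}\qquad\text{for all }j,\alpha\text{ and all }\nu>0 .$$
Identities in these classes are understood near $(0,T)$. A function belonging to every $A^b$ is called *flat*.

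We have $A^aA^b\subset A^{a+b}$, and $L^b\in A^b$ for $b\ge0$. A spatial derivative lowers the order by one, while *a time derivative preserves it*. For $b>0$, the integral $\int_0^{x_2}$ maps $A^b$ to $A^{b+1}$.

With $y=x/L$ we have $\partial_t|_y=\partial_t|_x+(L'/L)\,x\cdot\nabla$. Together with (9), this gives three facts.

- **(a)** If $G(y)$ is smooth, and homogeneous of degree $b$ outside a compact set, then $L^bG(x/L)\in A^b$. Indeed, this function is independent of $t$ where $|x|\gg L$, and elsewhere $r\asymp L$.
- **(b)** Suppose that $|\partial_t^j\partial_y^\alpha G|\le C_{j,\alpha,\nu}L^{-\nu}\langle y\rangle^{b-|\alpha|}$ for all $j,\alpha$ and $\nu>0$. Then $L^aG(x/L,t)\in A^a$ for every $a>b$. Indeed, its derivatives are bounded by $CL^{a-b-\nu}r^{b-|\alpha|}$.
- **(c)** If $g\in A^b$ is cut off to small $r$, then $G(y,t)=L^{-b}g(Ly,t)$ satisfies the hypothesis of (b).

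By (a), $h_\pm\in A^1$, and the cutoffs defining $\zeta$ are in $A^0$. Hence traces on the interfaces, and the extension $\eta\mapsto\zeta$, preserve the classes. So (H) applies to them.

Put $w_0=R_kw_*$. Then $\mathcal N_L(w_0)=0$. By Proposition 4, (a) and (b),

$$w_0\in\mathbf A^k,\qquad w_0-\vartheta(x/L)\,w^h\in L^{1/8}\mathbf A^{k-1/8}.\tag{10}$$

Write $\mathcal L=\mathcal N_L'(w_0)$ and $\mathcal L_0=\mathcal N_0'(w^h)$. Neither operator contains a time derivative.

### The linear problem

Let $K^b$ be the space of functions that are smooth on each closed sector away from the origin and satisfy
$$\int\big||x|^{|\alpha|-b}\partial^\alpha g\big|^2\,\frac{dx}{|x|^2}<\infty\qquad\text{for all }\alpha .$$
On the rays we use the measure $dx_2/|x_2|$. By Sobolev embedding, such functions satisfy $|\partial^\alpha g|\le C_\alpha|x|^{b-|\alpha|}$.

**Lemma 5.** There is a locally finite set $Z\subset\mathbb R$ such that $\mathcal L_0:\mathbf K^b\to\mathbf K^b$ is an isomorphism for $b\notin Z$. If $[b,b']\cap Z=\emptyset$, the two inverses agree on $\mathbf K^b\cap\mathbf K^{b'}$.

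*Proof.* We use Kondrat'ev's theorem [12]; for systems see [20, Chapter 3]. It concerns an elliptic boundary value problem on a cylinder with compact smooth cross-section, with coefficients independent of the axial variable. Such a problem is an isomorphism between exponentially weighted Sobolev spaces of every sufficiently high order, except for a locally finite set of weights. The inverses for two weights agree if no exceptional weight lies between them.

On the rays, $\partial_1\psi^h$ is nonzero and homogeneous of degree $\lambda$. So we can eliminate $\hat\eta$ from (6). This leaves a dilation-invariant elliptic transmission problem for $(\dot\psi,\dot p)$.

Use the variables $(\log|x|,\theta)$ and the unknowns $(\dot\psi,|x|^2\dot p)$, and multiply each equation by the appropriate power of $|x|$. Map the four angular intervals onto $[0,1]$ with alternating orientations. The result is an elliptic boundary value problem on $\mathbb R\times[0,1]$ of the kind just described. ∎

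**Lemma 6.** If $a>3/2$ and $g\in\mathbf A^a$, then there is $v\in\mathbf A^a$ with $\mathcal Lv=g$.

*Proof.* We first show that for any $b$ and any $g\in\mathbf A^b$, there is $v\in\mathbf A^b$ with

$$\mathcal Lv-g\in L^{1/8}\mathbf A^{b-1/8}.\tag{11}$$

Cut $g$ off to small $r$, and write $\vartheta_L=\vartheta(x/L)$. On the support of $\vartheta_L$, the phases are the fixed sectors and $r\asymp|x|$. So every time derivative of $\vartheta_Lg$ is bounded in $\mathbf K^{b-\nu}$, uniformly in $t$, for every $\nu>0$.

By Lemma 5, the inverse of $\mathcal L_0$ on these spaces is the same for all small $\nu>0$. It is independent of $t$, so it commutes with $\partial_t$. Therefore
$$v=\vartheta_L\,\mathcal L_0^{-1}(\vartheta_Lg)\in\mathbf A^b .$$

Let $M'$ be a large constant. Where $|x|\ge M'L$, we have $\mathcal L_0v=g$, and so $\mathcal Lv-g=(\mathcal L-\mathcal L_0)v$. By (10) and (H), this satisfies the bounds in (11). Where $|x|\le M'L$, we have $r\asymp L$, and these bounds follow from $\mathcal Lv-g\in\mathbf A^b$. This proves (11).

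The operator $\mathcal L$ commutes with multiplication by powers of $L$. We can therefore apply (11) $n$ times, where $b:=a-n/8\le3/2$. All the corrections lie in $\mathbf A^a$. The right-hand side that remains is $L^{a-b}g'$ with $g'\in\mathbf A^b$, which we cut off to small $r$.

By (c), each time derivative of $R_b^{-1}g'$ is $O(L^{-\nu})$ in $\mathbf S^{3/2}$, for every $\nu>0$. The same then holds for $\mathcal GR_b^{-1}g'$. Since $a>3/2$, fact (b) gives
$$R_a\mathcal GR_b^{-1}g'\in\mathbf A^a .$$
Because $\mathcal LR_a=R_a\mathcal N_1'(w_*)$, its image under $\mathcal L$ is $L^{a-b}g'$. ∎

### The nonlinear problem

Let $\mathcal E=\mathcal N_{L(t)}+\mathcal I$.

**Proposition 7.** There is $w\in w_0+\mathbf A^2$ such that $\mathcal E(w)$ is flat.

*Proof.* Note that $2=k+\varepsilon$. For $w\in w_0+\mathbf A^2$, the Jacobian differs from that of $w_0$ by an element of $A^\varepsilon$. So $J\asymp1$ near $(0,T)$, and $J^{-1}\in A^0$.

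We compare the orders of $\mathcal I$ and $\mathcal N_L$. The terms $D_tu$ and $u\cdot Du$ have orders $\lambda$ and $2\lambda-1$, whereas the viscous term has order $\lambda-2$. The term $\int_0^{x_2}\partial_tH$ has order $2$, whereas $\psi$ has order $k$. Thus $\mathcal I$ gains at least $\varepsilon$ in every entry. This is where $\varepsilon>0$ is essential.

It follows that $\mathcal E(w_0)=\mathcal I(w_0)\in\mathbf A^2$. Moreover, if $w\in w_0+\mathbf A^2$ and $v\in\mathbf A^a$ with $a\ge2$, then

$$\mathcal Lv\in\mathbf A^a,\qquad \mathcal E(w+v)-\mathcal E(w)-\mathcal Lv\in\mathbf A^{a+\varepsilon}.\tag{12}$$

Indeed, every term of the second expression contains a factor from $v$. The term either comes from $\mathcal I$, or contains a further factor from $v$ or from $w-w_0$. By (H), each alternative gains at least $\varepsilon$.

Suppose that $\mathcal E(w_n)\in\mathbf A^{2+n\varepsilon}$. By Lemma 6, choose $v_n\in\mathbf A^{2+n\varepsilon}$ with $\mathcal Lv_n=-\mathcal E(w_n)$, and put $w_{n+1}=w_n+v_n$. Then (12) gives $\mathcal E(w_{n+1})\in\mathbf A^{2+(n+1)\varepsilon}$.

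We sum the corrections by Borel's method. By (9), the cutoffs $\chi(r/s)$ are bounded in $A^0$, uniformly for small $s$. So $\chi(r/s)v_n\to0$ in every seminorm of $\mathbf A^{1+n\varepsilon}$ as $s\to0$. Choose $s_n\to0$ so that those seminorms with at most $n$ derivatives and $\nu=1$ are at most $2^{-n}$. Set
$$w=w_0+\sum_{n\ge0}\chi(r/s_n)\,v_n .$$
Then $w-w_n\in\mathbf A^{2+n\varepsilon}$ for every $n$. By (12), $\mathcal E(w)\in\mathbf A^{2+n\varepsilon}$ for every $n$. ∎

The profile satisfies symbol bounds, and the correction $w-w_0$ has relative size $O(r^{\varepsilon/2})$. So near $(0,T)$,

$$|u|\lesssim r^\lambda,\qquad |Du|\lesssim r^{-\varepsilon},\qquad \pm H_\pm\asymp(x_2^2+L^2)^{1/2},\qquad |\partial_2^2H_\pm|\lesssim(x_2^2+L^2)^{-1/2}.\tag{13}$$

In addition, $R_k^{-1}w\to w_*$ smoothly on bounded sets as $t\to T$. The limiting interfaces satisfy

$$H_\pm(0,T)=0,\qquad \partial_2H_\pm(x_2,T)=\pm m_\pm\operatorname{sgn}x_2+O(|x_2|^{\varepsilon/2}).\tag{14}$$

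## 6. Exact solutions with a smooth force

We return to physical coordinates. Call a function *tempered* if each of its derivatives is bounded by some negative power of $r$. The product of a flat function and a tempered function is flat.

The maps $\Phi^{\pm1}$ are tempered and $r\circ\Phi\asymp r$, so the residuals remain flat. Away from $(0,T)$, flatness only requires bounded derivatives.

**Step 1: localization.** Choose a small $s>0$, then a small $\tau>0$, and then a small $\tau'>0$, with $t_0:=T-\tau-\tau'>T/2$. Let $\beta(t)\in[0,1]$ be smooth, with $\beta=0$ for $t\le t_0$ and $\beta=1$ for $t\ge T-\tau$. For $|x_2|\le2s$ set
$$\Psi_\pm=\chi(x_2/s)\,\beta(t)\Big(L^k-\int_0^{x_2}\partial_tH_\pm\,dx_2'\Big),\qquad
\tilde H_\pm=H_\pm(x_2,T)+\int_t^T\partial_2\Psi_\pm\,dt' .$$
Then

$$\partial_t\tilde H_\pm+\partial_2\Psi_\pm=0.\tag{15}$$

We have $\tilde H=H$ where $|x_2|\le s/2$ and $t\ge T-\tau$. Also, $\tilde H$ is independent of time for $|x_2|\ge s$ and for $t\le t_0$.

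For $|x_2|\ge s/2$ and $t\ge T-\tau$, we have $\tilde H=H(\cdot,T)+O(\tau)$. For $t\le T-\tau$, we have $\tilde H=\tilde H(\cdot,T-\tau)+O(\tau')$. By the order in which the parameters were chosen, $\pm\tilde H_\pm\asymp(x_2^2+L^2)^{1/2}$ throughout. So the graphs $\Gamma_\pm=\{x_1=\tilde H_\pm\}$ are smooth and disjoint for $t<T$, and $\tilde H_\pm$ and $1/\tilde H_\pm$ are tempered.

Let $\Pi=\{|x_1|<Cs,\ |x_2|<2s\}$, where $C$ is independent of $s$ and $Cs>2\sup|\tilde H_\pm|$.

Multiply each $\psi_i$ and $p_i$ by a smooth cutoff that equals $1$ near $(0,T)$ and is supported in $\{|x|<s/2,\ t>T-\tau\}$. Define
$$f_i=\partial_tu_i+u_i\cdot\nabla u_i+\rho_i^{-1}(\nabla p_i-\mu_i\Delta u_i).$$
The functions $f_i$ are flat. So are the interface defects $[\psi]$, $[\partial_1\psi]$, $[\sigma]N$ and $\psi_0|_{\Gamma_\pm}-\Psi_\pm$. All of them vanish for $|x_2|\ge s$ and for $t\le t_0$.

**Step 2: exact interface conditions and smoothness of the force.** Fix one interface and put $d=x_1-\tilde H$. Given flat functions $A_j(x_2,t)$, $j\ge0$, consider

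$$\sum_{j\ge0}A_j\,d^{\,j}\,\chi\Big(\frac{d}{\delta_j\tilde H}\Big),\qquad 0<\delta_j\le\tfrac12 .\tag{16}$$

Derivatives of order less than $j$ of the $j$-th term are bounded by $C_j\delta_jr^j$. Choose $\delta_j$ so that $C_j\delta_j\le2^{-j}$. Then the sum is flat, and its Taylor series in $d$ at the interface is $\sum A_jd^j$. It is supported in $|d|\le|\tilde H|/2$, so it does not reach the other interface.

First add such functions to $\psi_0$ so that $\psi_0=\Psi_\pm$ on $\Gamma_\pm$. By (15), the interfaces then move exactly with the velocity $u_0$. From now on keep $\psi_0,p_0,f_0$ fixed.

In each drop we add to $\psi_\pm$ and $p_\pm$ functions with Taylor series $\sum A_jd^j$ and $\sum B_jd^j$. The coefficients are chosen recursively. Choose $A_0$ and $A_1$ so that $[\psi]=[\partial_1\psi]=0$. By (7), choose $A_2$ and $B_0$ so that $[\sigma]N=0$.

For $j\ge0$, the terms $A_{j+3}d^{j+3}$ and $B_{j+1}d^{j+1}$ do not affect these conditions. They change $\rho_\pm f_\pm$ by
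$$(j+1)\,d^{\,j}\Big(B_{j+1}N-(j+2)(j+3)\,\mu_\pm|N|^2A_{j+3}N^\perp\Big)+O(d^{\,j+1}).$$
The inertial terms contribute only to the remainder. Since $|N|\ge1$, there is a unique choice that makes the $j$-th Taylor coefficients of $f_\pm$ and $f_0$ agree. It leaves the earlier coefficients unchanged.

By induction all $A_j,B_j$ are flat, and they vanish for $|x_2|\ge s$ and for $t\le t_0$. We realize the two series by (16).

All the interface conditions now hold exactly, and the forces $f_i$ agree to infinite order along the interfaces. They therefore define one function $f\in C^\infty(\mathbb R^2\times[0,T))$. It is flat, so all its derivatives are bounded, and it extends smoothly past $t=T$ with compact support.

We have obtained a classical solution of (1) in $\Pi$. The functions $u,p,f$ vanish near $\partial\Pi$ and for $t\le t_0$.

**Step 3: the solution in Theorem 1.** Outside $\Pi$, close each $\Gamma_\pm$ by a fixed smooth arc, and take $u=p=f=0$ there. If $s$ is small, we can arrange that the two resulting drops $\Omega'_\pm$ at time $t_0$ are disjoint and have the same areas as $\Omega_\pm$.

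It remains to move $\Omega_\pm$ to $\Omega_\pm'$ during $[0,T/2]$, starting and ending at rest. By the disc theorem, there is a smooth isotopy $\phi_t$ of the plane, constant near both ends of the interval, that carries $\Omega_\pm$ to $\Omega_\pm'$.

To correct the areas, choose a smooth function $\varrho_t>0$ that equals $|\Omega_\pm|/|\phi_t(\Omega_\pm)|$ on $\phi_t(\Omega_\pm)$. Take it equal to $1$ for large $|x|$ and near both end times. Compose $\phi_t$ with the diffeomorphism
$$x\mapsto\Big(\int_0^{x_1}\varrho_t(y,x_2)\,dy,\ x_2\Big),$$
whose Jacobian is $\varrho_t$. The moving drops now have constant areas.

The normal velocity of each boundary therefore has mean zero. So it is the normal component of $\nabla^\perp\psi_0$ for a smooth, compactly supported $\psi_0$ that vanishes near both end times. Take $p_0=0$ and repeat the recursion of Step 2, with $d$ the signed distance and with the ordinary Borel lemma. This gives a classical solution with a smooth, compactly supported force that performs the required motion.

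Items 1 and 2 of the theorem follow from (13) and the convergence $R_k^{-1}w\to w_*$. For the lower bounds, note that the profile has non-constant velocity, and that its interfaces are not straight because their asymptotic slopes differ. Item 3 follows from (14), from $m_\pm>1$, and from the flatness of $f$.

**Step 4: the solution in Theorem 2.** Choose a short open interval of densities on which $\tilde\mu'\ne0$ and $\sup\tilde\mu/\inf\tilde\mu<1+\delta$. The cone $\mathcal V$ accumulates at $(1,1,1)$. So this interval contains densities $\rho_0,\rho_\pm$ whose viscosities form a triple in $\mathcal V$. Apply Steps 1 and 2 to them.

Outside $\Pi$, join the two upper ends of $\Gamma_\pm$ by a short arc. Join the two lower ends by a long arc that passes to the right of $\Pi$, above the short arc, and to the left of $\Pi$. The resulting smooth Jordan curve bounds a horseshoe $\Omega$ that contains both pieces of the drops.

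In $\Omega\setminus\Pi$, interpolate the density smoothly between $\rho_+$ and $\rho_-$ within the chosen interval. Since $u=p=f=0$ there, (1) still holds. The singularity is the same as before.

## 7. Uniqueness

The following lemma completes the proofs of both theorems. The argument is the Lagrangian one of Danchin and Mucha [6].

**Lemma 8.** Let $(u,p)$ be one of the solutions above. If $\tilde u$ is a regular solution on $[0,T']$, $T'<T$, with the same data and force, then $\tilde u=u$.

*Proof.* It suffices to prove equality for a short time after any time up to which the solutions agree. Call that time $0$, and let $\rho,\mu$ be the coefficients at that time.

Let $X,\tilde X$ be the two flows. Put $v=u\circ X$, $e=\tilde u\circ\tilde X-v$, $A=(\nabla X)^{-1}$ and $\tilde A=(\nabla\tilde X)^{-1}$. The functions $v$, $\nabla v$, $\partial_tv$ and $p$ are bounded. Write $\|\cdot\|$ for the $L^2(\mathbb R^2)$ norm, and let $E(t)^2=\int_0^t\|\nabla e\|^2$.

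Since $\det\nabla X=1$, the matrix $A$ is linear in $\nabla X$, and likewise for $\tilde A$. Hence
$$\|\tilde A-A\|\le C\sqrt t\,E,\qquad \|\partial_t(\tilde A-A)\|\le C\|\nabla e\|,\qquad \|\tilde A-I\|_{L^\infty}\le Ct .$$
Piola's identity reads $\operatorname{div}(Az)=\operatorname{tr}(\nabla z\,A)$. It shows that, for small $t$, the equation
$$\xi=\nabla\Delta^{-1}\operatorname{div}\big((I-\tilde A)\xi+(A-\tilde A)v\big)$$
can be solved by contraction in $H^1$, with
$$\|\xi\|_{H^1}\le C\sqrt t\,E,\qquad \|\partial_t\xi\|\le C\big(\|\nabla e\|+\sqrt t\,E\big).$$
Then $z=e-\xi$ satisfies $\operatorname{div}(\tilde Az)=0$.

Test the difference of the two Lagrangian momentum equations with $z$. The pressure of $\tilde u$ drops out, and that of $u$ contributes at most $C\|\tilde A-A\|\,\|\nabla z\|$. By Korn's inequality,
$$\frac{d}{dt}\int\rho|z|^2+C^{-1}\|\nabla z\|^2\le C\sqrt t\,E\,\|\nabla z\|+C\big(\|\partial_t\xi\|+\|\tilde X-X\|\big)\|z\| .$$
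Let $U(t)=\sup_{[0,t]}\|z\|$. Then $\|\tilde X-X\|\le Ct(U+E)$. Integrating in time gives
$$U^2+E^2\le C\sqrt t\,(U^2+E^2).$$
So $U=E=0$ for small $t$, and $e=0$. ∎

A regular solution on $[0,T]$ would coincide with $u$ on $[0,T)$. This is impossible, since $\|\nabla u(t)\|_{L^\infty}\asymp e^{\varepsilon/(T-t)}$. Theorems 1 and 2 are proved. ∎

## References

1. S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II*, Comm. Pure Appl. Math. 17 (1964).
2. S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).
3. D. M. Anderson, S. H. Davis, *Two-fluid viscous flow in a corner*, J. Fluid Mech. 257 (1993).
4. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, *Splash singularities for the free boundary Navier–Stokes equations*, arXiv:1504.02775.
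5. D. Coutand, S. Shkoller, *On the splash singularity for the free-surface of a Navier–Stokes fluid*, arXiv:1505.01929.
6. R. Danchin, P. B. Mucha, *The incompressible Navier–Stokes equations in vacuum*, Comm. Pure Appl. Math. 72 (2019).
7. I. V. Denisova, *Global $L_2$-solvability of a problem governing two-phase fluid motion without surface tension*, Port. Math. 71 (2014).
8. F. Gancedo, E. García-Juárez, *Global regularity of 2D density patches for inhomogeneous Navier–Stokes*, arXiv:1612.08665.
9. F. Gancedo, E. García-Juárez, *Global regularity of 2D Navier–Stokes free boundary with small viscosity contrast*, arXiv:2109.08764.
10. F. Gancedo, E. García-Juárez, P. Luna-Velasco, *On 2D Navier–Stokes free boundary: nonnegative density and small viscosity contrast*, arXiv:2507.09333.
11. Y. Giga, Z. Gu, *On existence of a collapsed bubble with surface tension in viscous incompressible fluid*, arXiv:2606.31266.
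12. V. A. Kondrat'ev, *Boundary value problems for elliptic equations in domains with conical or angular points*, Trudy Moskov. Mat. Obshch. 16 (1967).
13. J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).
14. Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379; see also arXiv:2609.35406 and arXiv:2611.06869.
15. X. Liao, P. Zhang, *Global regularities of two-dimensional density patch for inhomogeneous incompressible viscous flow with general density*, arXiv:1604.07922.
16. X. Liao, R. Zimmermann, *Global-in-time well-posedness for the two-dimensional incompressible Navier–Stokes equations with freely transported viscosity coefficient*, arXiv:2409.06517.
17. P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 1*, Oxford University Press, 1996.
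18. S. Maryani, H. Saito, *On the $\mathcal R$-boundedness of solution operator families for two-phase Stokes resolvent equations*, Differential Integral Equations 30 (2017); arXiv:1606.08625.
19. H. K. Moffatt, *Viscous and resistive eddies near a sharp corner*, J. Fluid Mech. 18 (1964).
20. S. A. Nazarov, B. A. Plamenevsky, *Elliptic Problems in Domains with Piecewise Smooth Boundaries*, de Gruyter, 1994.
21. M. Paicu, P. Zhang, *Striated regularity of 2-D inhomogeneous incompressible Navier–Stokes system with variable viscosity*, Comm. Math. Phys. 376 (2020).
22. H. Saito, Y. Shibata, X. Zhang, *Some free boundary problem for two phase inhomogeneous incompressible flow*, arXiv:1811.02179.
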